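\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Ricci flows from singular spaces]{Uniqueness and stability of Ricci flows from singular spaces with scalar curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete manifold with a scalar curvature lower bound and almost Euclidean local entropy admits a Ricci flow for a uniform time. We prove in every dimension that this flow depends continuously on the initial metric in very weak topologies, and that a flow coming out of a singular limit is determined by that limit. Only the scalar curvature is required to be bounded below. We give three applications. Every Ricci limit space with almost Euclidean volume ratios carries a canonical Ricci flow. Scalar curvature lower bounds pass to closed smooth limits under $d_p$ convergence, and under noncollapsed Gromov--Hausdorff convergence with a Ricci lower bound. Finally, on a manifold with nonnegative Ricci curvature and almost maximal volume growth, every blow-down of the flow is an expanding soliton.
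\end{abstract}

\maketitle

\section{Introduction}

Hamilton's Ricci flow \cite{H1},
$$\frac{\partial}{\partial t}g(t)=-2Rc(g(t)),$$
can regularize metrics about which very little is known. Perelman's pseudolocality theorem \cite{P} bounds its curvature using only an initial scalar curvature lower bound and an almost Euclidean isoperimetric inequality. Wang \cite{W1,W2} replaced these assumptions by a lower bound for the local entropy
$$
\boldsymbol{\nu}(\Omega,g,\tau)=\inf\Big\{\int_\Omega\big(s(4|\nabla\varphi|^2+R\varphi^2)-\varphi^2\log\varphi^2\big)dV-n-\frac n2\log(4\pi s)\Big\},
$$
where $0<s\le\tau$, $\varphi\in C_c^\infty(\Omega)$ and $\int\varphi^2dV=1$. Cheng \cite{Cheng} turned pseudolocality into an existence theorem with no bound on the initial curvature.

We call a complete metric $g$ on $M^n$ \emph{$\delta$-admissible} if
$$R_g\ge-1\quad\text{and}\quad\boldsymbol{\nu}(B_g(x,\delta^{-1}),g,1)\ge-\delta^2\quad\text{for all }x\in M.$$
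After rescaling, this holds if $R$ is bounded below and all unit balls satisfy an almost Euclidean isoperimetric inequality \cite[Lemma 3.5]{W1}. We call a complete Ricci flow on $M\times(0,T]$ an \emph{$\alpha$-flow} if
\begin{equation}\label{alpha}
|Rm|\le\frac\alpha t,\qquad \operatorname{inj}(g(t))\ge\frac{\sqrt t}{\alpha},\qquad R\ge-\frac1T .
\end{equation}
The class of $\alpha$-flows is preserved by parabolic rescaling and by decreasing $T$. Cheng's theorem, with the injectivity radius estimate of Huang and Peng and the scalar curvature estimate of Chen, reads as follows.

\begin{thm}[{\cite[Theorem 4.3]{Cheng}, \cite[Theorem 1.1]{HP}, \cite[Corollary 2.3]{Chen}}]\label{existence}
For each $\alpha>0$ and $n\ge2$ there are $\delta,T\in(0,1]$ such that every $\delta$-admissible metric is the initial metric of an $\alpha$-flow that is smooth on $M\times[0,T]$.
\end{thm}

For a fixed smooth initial metric this flow is unique, by a theorem of Lee \cite{Lee}. But the main use of such uniform estimates is to pass to limits. Admissible metrics may converge to a singular space, and a subsequence of their flows then converges to a flow coming out of that space. Does this flow depend only on the space, or also on the approximating sequence? The question is already of interest when the limit is smooth.

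On surfaces, uniqueness from rough data was proved by Topping and Yin \cite{TY}. In higher dimensions it is known for continuous initial metrics \cite{BG} and for certain Alexandrov spaces \cite{F}. Flower, Lee and Schulze \cite{FLS} recently proved it for flows with nonnegative sectional curvature and scaling invariant curvature bounds; see also the stability estimates in \cite{DSS}. These results do not cover limits of admissible metrics. Such limits need not be continuous metrics, and in high dimensions the flow does not even preserve a Ricci lower bound. We answer the question for these limits in every dimension.

Some care is needed in saying what the initial data are. Lee, Naber and Neumayer \cite{LNN} showed that Riemannian distances can collapse along admissible metrics while volumes do not. They introduced instead, for $n<p<\infty$, the distance
\begin{equation}\label{dp}
d_{p,g}(x,y)=\sup\Big\{|\phi(x)-\phi(y)|:\int_M|d\phi|_g^p\,dV_g\le1\Big\}.
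\end{equation}
Alternatively, one can keep the Riemannian distance and add an upper volume bound, as in \cite{N}. We allow both. When $\alpha$ is small, every $\alpha$-flow has a measurable \emph{initial trace} $g_0=\lim_{t\to0}g(t)$; see Corollary \ref{trace}.

\begin{defn}\label{initial}
A pseudometric $d$ on $M$ is an \emph{initial $p$-distance} of an $\alpha$-flow in the following cases.
\begin{enumerate}
\item For $n<p<\infty$: if $d_p^-\le d\le d_p^+$. Here $d_p^\pm$ are defined by \eqref{dp} for $g_0$, with $\phi\in C_c^\infty$ for $d_p^-$ and $\phi\in C^0\cap W^{1,1}_{loc}$ for $d_p^+$.
\item For $p=\infty$: if $d\le d_{g(t)}+\sqrt t$ for all $t\in(0,T]$, and $m=dV_{g_0}$ satisfies
\begin{equation}\label{density}
\limsup_{r\to0}\ \sup_x\frac{m(B_d(x,r))}{\omega_nr^n}\le1 .
\end{equation}
\end{enumerate}
\end{defn}

For small $\alpha$, the inequality $d\le d_{g(t)}+\sqrt t$ is automatic if $d=\lim_{t\to0}d_{g(t)}$. Condition \eqref{density} holds on noncollapsed Ricci limit spaces by Bishop's inequality. Our main theorem says that the initial metric space determines the flow.

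\begin{thm}\label{main}
For each $n\ge2$ and $p\in(n,\infty]$ there is $\alpha_0>0$ with the following property. Let $(M^n,g(t))$ and $(\tilde M^n,\tilde g(t))$ be $\alpha_0$-flows on $(0,T]$, with initial $p$-distances $d$ and $\tilde d$. Then $d$ and $\tilde d$ are metrics, and every isometry $f:(M,d)\to(\tilde M,\tilde d)$ is a smooth diffeomorphism satisfying
$$f^*\tilde g(t)=g(t)\qquad\text{for all }t\in(0,T].$$
\end{thm}

From now on, $\delta$ and $T$ are the constants given by Theorem \ref{existence} for $\alpha=\alpha_0$. Uniqueness yields continuous dependence.

\begin{thm}\label{continuity}
Let $(M_i^n,g_i)$ be $\delta$-admissible, with flows $g_i(t)$. Assume one of the following.
\begin{enumerate}
\item[(a)] $p<\infty$, the $M_i$ are closed, and $(M_i,d_{p,g_i})$ converges in the Gromov--Hausdorff sense to a compact metric space $(X,d)$.
\item[(b)] $p=\infty$, and $(M_i,d_{g_i},dV_{g_i},x_i)$ converges in the pointed measured Gromov--Hausdorff sense to a proper space $(X,d,m,x)$ satisfying \eqref{density}.
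\end{enumerate}
Then $X$ carries exactly one smooth structure and $\alpha_0$-flow $g(t)$, $t\in(0,T]$, for which $d$ is an initial $p$-distance. The whole sequence $g_i(t)$ converges to $g(t)$ for $t\in(0,T]$ in the smooth Cheeger--Gromov sense, pointed in case \textup{(b)}.
\end{thm}

The first application is to Ricci limit spaces. Let $\mathcal X_\epsilon$ be the class of pointed Gromov--Hausdorff limits of complete $n$-manifolds satisfying
\begin{equation}\label{ricci}
Rc\ge-\epsilon,\qquad \Vol B(y,1)\ge(1-\epsilon)\omega_n\quad\text{for all }y.
\end{equation}

\begin{cor}\label{limits}
There are $\epsilon,T'>0$, depending only on $n$, such that each $X\in\mathcal X_\epsilon$ carries a canonical smooth structure and Ricci flow on $(0,T']$. This flow is the limit of the flows of every sequence satisfying \eqref{ricci} that converges to $X$. It depends continuously on $X\in\mathcal X_\epsilon$, and every isometry of $X$ is smooth and preserves it.
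\end{cor}

Gromov \cite{G} proved that scalar curvature lower bounds survive $C^0$ convergence of metrics, and Bamler \cite{B} gave a proof by Ricci flow. They do not survive uniform convergence of distance functions \cite{LT}. Our second application extends Gromov's theorem to three weak notions of convergence.

\begin{cor}\label{scalar}
Let $(M_i,g_i)$ and $(M,g)$ be closed smooth $n$-manifolds with $R_{g_i}\ge\kappa$. Assume one of the following.
\begin{enumerate}
\item The $g_i$ are $\delta$-admissible and $(M_i,d_{p,g_i})\to(M,d_{p,g})$ in the Gromov--Hausdorff sense.
\item The $g_i$ are $\delta$-admissible and $(M_i,g_i)\to(M,g)$ in the measured Gromov--Hausdorff sense.
\item The $g_i$ have a uniform Ricci lower bound and $(M_i,g_i)\to(M,g)$ in the Gromov--Hausdorff sense.
\end{enumerate}
Then $R_g\ge\kappa$. If $\kappa>0$, then for large $i$ the metric $g_i$ is, up to diffeomorphism, joined to $g$ by a path of metrics of positive scalar curvature.
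\end{cor}

Schulze and Simon \cite{SS} showed that blow-downs of flows with nonnegative curvature operator and Euclidean volume growth are expanding solitons; see \cite{CLP} for the PIC1 condition. Our third application needs no curvature condition that is preserved by the flow, beyond the scalar one.

\begin{cor}\label{expander}
Let $(N^n,h)$ be complete, with $Rc\ge0$ and asymptotic volume ratio at least $1-\epsilon$. Then $h$ has a Ricci flow $h(t)$ for all $t\ge0$. If $\lambda_i\to0$ and $(N,\lambda_i^2h,x)$ converges to a tangent cone at infinity, then $\lambda_i^2h(\lambda_i^{-2}t)$ converges smoothly for $t>0$ to an expanding Ricci soliton that depends only on that cone.
\end{cor}

Some hypothesis such as the smallness of $\alpha_0$ is needed, since in dimensions $n\ge5$ different expanding solitons can come out of the same cone \cite{AK}. We do not treat large $\alpha$ in dimensions three and four. Nor do we construct flows from spaces that are not limits of admissible metrics.

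In Section 2 we collect known estimates and prove the key integral bound for the curvature. Section 3 contains the proof of Theorem \ref{main}. In Section 4 we prove Theorem \ref{continuity} and the three corollaries.

\section{Preliminaries}

Manifolds are connected. We write $d_t$, $B_t$, $dV_t$ for the distance, balls and volume form of $g(t)$. Constants $C,c>0$ depend only on $n$ and $p$ unless indicated. Set
$$P=3n+\frac{(p+n)^2}{p-n}\quad(P=3n\text{ if }p=\infty),\qquad\beta=\frac1{2P+6}\le\frac1{18}.$$
We always take $\alpha$ so small that each of the finitely many quantities $C(n)\alpha$ below is at most $\beta$. In this section all $\alpha$-flows are rescaled so that $T=1$.

We first recall the standard consequences of \eqref{alpha}.

\begin{lem}\label{basic}
An $\alpha$-flow satisfies the following for $0<s<t\le1$.
\begin{enumerate}
\item $|\nabla^kRm|\le C_kt^{-1-k/2}$ \cite{Shi}.
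\item The norms of tensors of rank at most three, and the volume forms, for $g(s)$ and $g(t)$ differ by a factor at most $(t/s)^\beta$. Moreover $dV_t\le e\,dV_s$.
\item $d_s\le d_t+\sqrt t$ \cite[Lemma 8.3]{P}. This includes $s=0$ if the flow is smooth there.
\end{enumerate}
Every sequence of pointed $\alpha$-flows has a subsequence converging smoothly on $(0,1]$ to an $\alpha$-flow \cite{H2}.
\end{lem}

We compare two flows by the harmonic map heat flow between them, following Chen and Zhu \cite{CZ} and Lee \cite{Lee}.

\begin{lem}[{\cite[Section 2.4]{Lee}}]\label{deturck}
There is $\eta_0(n)>0$ with the following property. Let $g(t)$ and $\tilde g(t)$ be Ricci flows, and let $F(t):M\to\tilde M$ be diffeomorphisms solving
\begin{equation}\label{hmhf}
\partial_tF=\Delta_{g(t),\tilde g(t)}F .
\end{equation}
Put $\hat g=(F^{-1})^*g$ and $h=\hat g-\tilde g$. If $|h|\le\eta_0$, then
$$(\partial_t-\hat g^{ij}\nabla_i\nabla_j)|h|^2\le-|\nabla h|^2+C(n)|Rm||h|^2,$$
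where norms, connection and curvature are those of $\tilde g(t)$.
\end{lem}

Next we introduce a weight. Given $o\in M$, mollify $d_1(o,\cdot)$ to get a smooth function $\rho$ with $|\rho-d_1(o,\cdot)|+|\nabla\rho|+|\nabla^2\rho|\le C$ with respect to $g(1)$. Put $w=e^{-\rho}$. Since $\alpha$ is small, volume comparison gives $\int w\,dV_1\le C$. By Lemma \ref{basic}, the connections of $g(t)$ and $g(1)$ differ by at most $Ct^{-1/2-\beta}$ in the norm of $g(1)$. Hence, with respect to $g(t)$,
\begin{equation}\label{weight}
|\nabla w|\le Ct^{-\beta}w,\qquad|\Delta w|\le Ct^{-3/4}w .
\end{equation}

The pointwise bound $|Rm|\le\alpha/t$ only gives $|Rm|^2\le Ct^{-2}$. The next proposition gains almost a full power of $t$ on average. It is the main use of the scalar curvature bound.

\begin{prop}\label{key}
Every $\alpha$-flow satisfies
$$\int_0^1t^{2\beta}\int_Mw|Rm|^2\,dV_t\,dt\le C .$$
\end{prop}

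\begin{proof}
Let $S,I,J,I_1,J_1$ be the integrals against $w\,dV_t$ of
$$R+1,\qquad|Rm|^2,\qquad|Rc|^2,\qquad|\nabla Rm|^2,\qquad|\nabla Rc|^2,$$
respectively. At a positive time all derivatives of the curvature are bounded, so we may integrate by parts. Put $b(t)=\beta/t+C_1t^{-3/4}$ with $C_1$ large, and $A(t)=\exp(-\int_t^1b)$. Then $A'=bA$ and $ct^\beta\le A\le t^\beta$.

Since $R+1\ge0$ and $R\le\beta/t$, the evolution equation of $R$ and \eqref{weight} give
$$S'=\int_M\Big((R+1)\Delta w+w\big(2|Rc|^2-R(R+1)\big)\Big)dV_t\ge2J-bS .$$
Thus $(AS)'\ge2AJ$. As $S\ge0$ and $S(1)\le C$, we get
\begin{equation}\label{ric}
\int_0^1AJ\,dt\le C .
\end{equation}

We now pass from $Rc$ to $Rm$. The second Bianchi identity gives
$$|\nabla Rm|^2=2\nabla_mR_{ijkl}\nabla_iR_{mjkl},\qquad|\operatorname{div}Rm|\le2|\nabla Rc|.$$
Integrate by parts in $m$, commute the derivatives, and integrate by parts in $i$. This yields
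$$I_1\le8J_1+C(n)\int_M\big(w|Rm|^3+|\nabla w||Rm||\nabla Rm|\big)dV_t .$$
By Young's inequality and \eqref{weight}, for small $\alpha$ and large $C_1$ we obtain
$$I_1\le16J_1+\tfrac16bI .$$
In the same way, the evolution equations of $|Rm|^2$ and $|Rc|^2$ give
$$I'\ge-2I_1-\tfrac13bI,\qquad J'\le-2J_1+\tfrac1{48}bI .$$
So $D=I-16J$ satisfies $D'\ge-bI=-b(D+16J)$, that is, $(AD)'\ge-16bAJ$. Integrating over $[t,1]$ and using \eqref{ric}, we find $A(t)D(t)\le C/t$. Therefore $I\le16J+Ct^{-1-\beta}$. Multiply by $t^{2\beta}$, integrate, and use \eqref{ric} once more.
\end{proof}

Lee, Naber and Neumayer \cite{LNN} proved $L^P$ bounds for the initial metric in terms of $g(1)$. We need a version with a rate, which follows from Proposition \ref{key}.

\begin{cor}\label{trace}
For every $\alpha$-flow there is a measurable metric $g_0$ such that
$$\|g(t)-g_0\|_{L^P(w\,dV_1)}+\|g(t)^{-1}-g_0^{-1}\|_{L^P(w\,dV_1)}\le Ct^{1/(2P)},$$
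where norms are taken with respect to $g(1)$. Consequently:
\begin{enumerate}
\item the densities $dV_t/dV_1$ are bounded in $L^2(w\,dV_1)$;
\item if pointed $\alpha$-flows converge smoothly on $(0,1]$, then their traces and the inverses of their traces converge in $L^P_{loc}$ to those of the limit.
\end{enumerate}
\end{cor}

\begin{proof}
We have $|\partial_sg|_{g(1)}^P\le Cs^{2-P-\beta P}|Rm|^2$ and $dV_1\le s^{-\beta}dV_s$. By H\"older's inequality and Proposition \ref{key},
$$\int_{t/2}^t\|\partial_sg\|_{L^P(w\,dV_1)}\,ds\le Ct^{1-1/P}\big(t^{2-P-\beta(P+3)}\big)^{1/P}=Ct^{1/(2P)} .$$
The same bound holds for $g^{-1}$. Summing over dyadic intervals proves the estimate. Then (1) follows because $P\ge n$, and (2) because the estimate is uniform.
\end{proof}

Call $x\in M$ \emph{$(L,t)$-flat} if $t|Rm|\le L^{-1}$ on $B_t(x,L\sqrt t)\times[t/L,Lt]$.

\begin{lem}\label{most}
Fix an $\alpha$-flow, a compact set $K\subset M$ and $L\ge1$. The $g(t)$-volume of the set of points of $K$ that are not $(L,t)$-flat tends to zero as $t\to0$.
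\end{lem}

\begin{proof}
Call this set $Z_t$, and let $t$ be small. For $x\in Z_t$, the derivative estimates in Lemma \ref{basic} give
$$\int_{t/2L}^{2Lt}\int_{B_t(x,2L\sqrt t)}|Rm|^2\,dV_s\,ds\ge c(L)\,t^{n/2-1}.$$
These balls have volume at most $C(L)t^{n/2}$ and lie in a fixed compact set. Integrate over $x\in Z_t$ and apply Fubini's theorem and Proposition \ref{key}. This gives $\Vol_{g(t)}(Z_t)\le Ct^{1-2\beta}$, with $C$ independent of $t$.
\end{proof}

\section{The proof of the uniqueness theorem}

We begin with an outline. At each scale $\sqrt t$, the map $f$ is almost an isometry from $g(t)$ to $\tilde g(t)$. We mollify $f$ at a small time $t_0$ and evolve it by \eqref{hmhf}. The solution stays close to $f$ at every later scale, so the difference $h$ of the two flows stays uniformly small. This alone does not give uniqueness: perturbations can grow like a small power of $t/t_0$, and at singular points $h$ has no pointwise rate of decay.

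We therefore estimate a weighted $L^2$ norm of $h$. Such energies have been used for the Ricci--DeTurck flow in \cite{SSS,DSS}. Here we use the same energy inequality twice. With Proposition \ref{key}, it turns mere convergence of the energy to zero into decay like a definite power of $t$. With $|Rm|\le\alpha/t$, it shows that the energy grows more slowly than this power. Hence the energy vanishes.

We first study initial distances under limits. Put $a=1-n/p$. If lengths are multiplied by $\lambda$, then an initial $p$-distance is multiplied by $\lambda^a$.

\begin{lem}\label{distances}
Let $(M_i,g_i(t),x_i)$ be $\alpha$-flows on $(0,1]$ converging smoothly to $(M,g(t),x_\infty)$, and let $d_i$ be initial $p$-distances.
\begin{enumerate}
\item The $d_i$ are locally equicontinuous. If $p<\infty$, every locally uniform limit is an initial $p$-distance of $g(t)$.
\item Suppose that the limit is the static Euclidean space. If $p=\infty$, suppose also that for each $r>0$,
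\begin{equation}\label{vol}
\limsup_{i\to\infty}\ \sup_y\Vol_{g_{i,0}}B_{d_i}(y,r)\le\omega_nr^n .
\end{equation}
Then $d_i(x,y)\to c_p|x-y|^a$ locally uniformly, for a constant $c_p=c_p(n)>0$. Moreover $d_i(x_i,y_i)\to\infty$ whenever $d_{g_i(1)}(x_i,y_i)\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p<\infty$ and $q=(n+p)/2$. By H\"older's inequality, Corollary \ref{trace} and the choice of $P$, a function of $p$-energy at most one for $g_{i,0}$ has gradient bounded in $L^q$ on each unit ball of $g_i(1)$. Morrey's inequality gives the equicontinuity.

A sequence of such functions subconverges, after subtracting constants, locally uniformly and weakly in $W^{1,q}_{loc}$. Along a subsequence the traces converge almost everywhere. By Egorov's theorem and weak lower semicontinuity, the limit function has $p$-energy at most one for $g_0$. Thus $\limsup d_i\le d_p^+$. On the other hand, the energies of a fixed $\phi\in C_c^\infty(M)$ converge, so $\liminf d_i\ge d_p^-$. This proves (1).

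On $\mathbb R^n$, $n\ge2$, any gradient in $L^p$ is an $L^p$ limit of gradients of functions in $C_c^\infty$. So $d_p^-=d_p^+$, and by invariance and scaling both equal $c_p|x-y|^a$. Testing with a bump function at scale $L$ gives $\liminf d_i(x_i,y_i)\ge cL^a$ for every $L$, if $y_i$ goes to infinity. This proves (2).

Now let $p=\infty$. For every $t$ we have $d_i\le t^{-\beta}d_{g_i(1)}+\sqrt t$, which gives (1). In the situation of (2), the inequality $d_i\le d_{g_i(t)}+\sqrt t$ gives $\limsup d_i(x,y)\le|x-y|$, locally uniformly.

Suppose that $d_i(x,y)\to r<|x-y|$ along a subsequence, and put $2s=|x-y|-r$. For large $i$, the ball $B_{d_i}(x,r+s)$ contains any given compact subset of the disjoint union $B(x,r+s)\cup B(y,s)$ of Euclidean balls. The volume forms of the traces converge in $L^1_{loc}$, so this contradicts \eqref{vol}. Hence $d_i(x,y)\to|x-y|$.

Finally, suppose that $y_i$ goes to infinity while $d_i(x_i,y_i)\le r$. Then $B_{d_i}(x_i,r+2)$ contains any given compact subset of $B(0,r+2)$ for large $i$. It also contains the distant ball $B_{g_i(1)}(y_i,1)$, whose $g_{i,0}$-volume is at least $c$ by Lemma \ref{basic}(2). This again contradicts \eqref{vol}.
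\end{proof}

By decreasing $T$ and rescaling, we can always arrange that $T=1$ and, when $p=\infty$, that
$$\Vol_{g_0}B_d(x,r)\le(1+\alpha)\omega_nr^n\qquad\text{for all }x\text{ and }r\le\alpha^{-1}.$$
We then say that the flow and its initial distance are \emph{normalized}. Take normalized $\alpha_i$-flows with $\alpha_i\to0$, and rescale them at arbitrary points and times $t_i\le1$. They subconverge to the static Euclidean space, and \eqref{vol} holds. So Lemma \ref{distances}(2) and an argument by contradiction give the following. If $\alpha$ is small, every normalized $\alpha$-flow satisfies
\begin{equation}\label{separate}
d_t(x,y)\ge\sqrt t\quad\Longrightarrow\quad d(x,y)\ge\tfrac12c_pt^{a/2}.
\end{equation}
Since $d_t\ge t^\beta d_1$ and $d$ is continuous, it follows that $d$ is a metric inducing the topology of $M$. In particular, the map $f$ in Theorem \ref{main} is a homeomorphism.

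Consider now normalized data $(g_i,\tilde g_i,f_i)$ as in Theorem \ref{main}, with points $x_i$ and times $t_i$. Rescale both flows so that $t_i$ becomes $1$. We call the sequence \emph{flat} if the flows, based at $x_i$ and $f_i(x_i)$, both converge to the static Euclidean space, and \eqref{vol} holds for both when $p=\infty$. By Lemma \ref{distances}(2):
\begin{equation}\label{flat}
\parbox{0.82\textwidth}{\emph{Along a flat sequence, $f_i$ and $f_i^{-1}$ subconverge locally uniformly to a Euclidean isometry and its inverse.}}
\end{equation}
As noted above, every sequence with $\alpha_i\to0$ has a flat subsequence. Thus, for small $\alpha$, the map $f$ sends $B_t(x,\sqrt t)$ into the $\tilde g(t)$-ball of radius $2\sqrt t$ about $f(x)$.

Fix a smooth nonnegative function $\chi$ on $\mathbb R$ that is positive near $0$ and vanishes on $[1,\infty)$. Define $f_t(x)$ as the center of mass, in $(\tilde M,\tilde g(t))$, of the image under $f$ of the measure $\chi(d_t(x,\cdot)^2/t)\,dV_t$. The dependence on $x$ is only through the smooth weight. So $f_t$ is smooth and $|\nabla^kdf_t|\le C_kt^{-k/2}$. Along a flat sequence, the maps $(f_i)_{t_i}$ subconverge smoothly to the same isometry as $f_i$.

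\begin{prop}\label{gauge}
Given $\eta\in(0,\frac12)$, the following holds for normalized data if $\alpha$ is small enough. For every $t_0\in(0,1)$, equation \eqref{hmhf} has a solution on $[t_0,1]$ with $F(t_0)=f_{t_0}$. Each $F(t)$ is a diffeomorphism, and
\begin{equation}\label{bounds}
|F^*\tilde g(t)-g(t)|_{g(t)}\le\eta,\qquad d_{\tilde g(t)}(F,f)\le\eta\sqrt t,\qquad|\nabla^kdF|\le C_kt^{-k/2}.
\end{equation}
\end{prop}

\begin{proof}
Both flows have bounded geometry on $[t_0,1]$, and $f_{t_0}$ has bounded derivatives. By standard parabolic theory there is a solution with bounded derivatives for a short time, and it continues as long as $|dF|$ is bounded. By \eqref{flat}, the first two bounds hold at $t_0$ when $\alpha$ is small.

Consider the maximal interval on which they hold with $1$ in place of $\eta$. On this interval, parabolic estimates in charts of size $\sqrt t$ give the third bound, up to and including the initial time. It suffices to show that on this interval the first two bounds hold as stated and $F(t)$ is injective. Indeed, the solution then exists up to time $1$, and $F(t)$ is an injective covering map.

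If this fails, we obtain data with $\alpha_i\to0$, initial times $t_{0,i}$, and points $(x_i,t_i)$ where one of the two bounds or injectivity fails. Rescale so that $t_i$ becomes $1$. After passing to a subsequence, the sequence is flat, $f_i$ converges to the identity of $\mathbb R^n$, and $t_{0,i}/t_i\to s\in[0,1]$.

If $s=1$, the derivative bounds show that $F_i(1)$ converges smoothly to the identity. If $s<1$, the maps $F_i$ subconverge smoothly to a solution $F_\infty$ of the linear heat equation on $\mathbb R^n\times(s,1]$, with
$$|F_\infty(x,t)-x|\le\sqrt t .$$
When $s=0$, this bound shows that $F_\infty$ has initial value the identity. When $s>0$, the same is true because the convergence holds up to time $s$ and the mollified maps converge to the identity. Bounded solutions of the heat equation are unique, so $F_\infty(x,t)=x$.

In all cases $F_i(1)$ converges smoothly to the identity on compact sets. Hence the two bounds hold at $(x_i,t_i)$ for large $i$. If $F_i(y_i,1)=F_i(x_i,1)$, then $f_i(y_i)$ is within distance $2$ of $f_i(x_i)$. By \eqref{flat}, $y_i$ stays in a compact set, and $C^1$ convergence forces $y_i=x_i$ for large $i$. This is a contradiction.
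\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
It is enough to prove the conclusion on an arbitrarily short initial time interval. It then extends to $(0,T]$ by the uniqueness of complete flows with bounded curvature \cite{CZ}. So we may assume that the data are normalized.

Fix a small $\eta=\eta(n,p)$ and take $\alpha_0$ as in Proposition \ref{gauge}. For $t_0\in(0,1)$ let $F=F^{t_0}$ be the solution given there, and let $h=(F^{-1})^*g-\tilde g$. Let $w$ be the weight of Section 2 on $\tilde M$, and put
$$E_{t_0}(t)=\int_{\tilde M}w|h|^2\,dV_{\tilde g(t)},\qquad t_0\le t\le1 .$$

\emph{Step 1: $E_{t_0}(t_0)\to0$ as $t_0\to0$.}
We have $|h|\le1$. By Corollary \ref{trace}(1), the measures $w\,dV_{\tilde g(t)}$ have uniformly small mass outside a large compact set. So it suffices to fix a compact set $\tilde K\subset\tilde M$ and $\sigma>0$, and to show that the $\tilde g(t_0)$-volume of $\tilde K\cap\{|h(t_0)|>\sigma\}$ tends to zero.

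We claim that there is $L$ with the following property for all small $t_0$: if both $x$ and $f_{t_0}(x)$ are $(L,t_0)$-flat, then $|h(t_0)|\le\sigma$ at $f_{t_0}(x)$. Otherwise we find counterexamples with $L_i\to\infty$ and $t_{0,i}\to0$. After rescaling, both flows subconverge to complete flat static flows on $(0,\infty)$. Their injectivity radius is at least $\sqrt t/\alpha_0$ for every $t$, so both are Euclidean. When $p=\infty$, condition \eqref{vol} follows from \eqref{density}. The sequence is therefore flat, and the mollified maps subconverge smoothly to an isometry. This contradiction proves the claim.

By \eqref{bounds}, $f_{t_0}$ is $2$-bi-Lipschitz from $g(t_0)$ to $\tilde g(t_0)$, and $d_{\tilde g(1)}(f_{t_0},f)\le t_0^{1/2-\beta}$. Hence $f_{t_0}^{-1}(\tilde K)$ lies in a fixed compact subset of $M$. Applying Lemma \ref{most} to both flows completes Step 1.

\emph{Step 2: the energy inequality.}
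In this step all geometric quantities are those of $\tilde g(t)$. Integration by parts and \eqref{weight} give
\begin{align*}
\int w\,\hat g^{ij}\nabla_i\nabla_j|h|^2&\le C\int\big(w|\nabla h|+|\nabla w|\big)|h||\nabla h|\\
&\le\int w|\nabla h|^2+Ct^{-2\beta}\int w|h|^2,
\end{align*}
provided $\eta$ is small. With Lemma \ref{deturck}, we obtain
\begin{equation}\label{energy}
E_{t_0}'(t)\le C(n)\int w|Rm||h|^2+Ct^{-2\beta}E_{t_0}(t).
\end{equation}
The coefficient $t^{-2\beta}$ is integrable on $(0,1]$.

\emph{Step 3: the energy tends to zero.}
Let $t_0<s<t\le1$. By the Cauchy--Schwarz inequality, Corollary \ref{trace}(1) and Proposition \ref{key},
$$\int_0^s\int w|Rm|\,dV_{\tilde g(\tau)}\,d\tau\le C\Big(\int_0^s\tau^{-2\beta}d\tau\Big)^{1/2}\le Cs^{1/2-\beta}.$$
Using $|h|\le1$ in \eqref{energy} on $[t_0,s]$, we get
$$E_{t_0}(s)\le C\big(E_{t_0}(t_0)+s^{1/2-\beta}\big).$$
On $[s,t]$ we use instead the pointwise bound on the curvature, together with $C(n)\alpha_0\le\beta$. This gives
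$$E_{t_0}(t)\le Cs^{-\beta}E_{t_0}(s).$$
By Step 1,
$$\limsup_{t_0\to0}E_{t_0}(t)\le Cs^{1/2-2\beta}.$$
Since $s\in(0,t)$ is arbitrary, $E_{t_0}(t)\to0$ for each $t\in(0,1]$.

\emph{Step 4: conclusion.}
By \eqref{bounds}, the maps $F^{t_0}$ subconverge smoothly on $M\times(0,1]$ to a solution $F$ of \eqref{hmhf}. Step 3 shows that $F(t)^*\tilde g(t)=g(t)$ for every $t$. A local isometry is harmonic, so $\partial_tF=0$. Finally,
$$d_{\tilde g(1)}(F,f)\le t^{-\beta}d_{\tilde g(t)}(F,f)\le t^{1/2-\beta}\qquad\text{for every }t\in(0,1].$$
Hence $f=F$. Thus $f$ is a bijective smooth local isometry from $g(t)$ to $\tilde g(t)$ for every $t$.
\end{proof}

\section{The applications of the uniqueness theorem}

We prove Theorem \ref{continuity} in a slightly stronger form, which does not require admissibility.

\begin{thm}\label{stronger}
The conclusion of Theorem \ref{continuity} holds for any sequence of $\alpha_0$-flows that are smooth on a common interval $[0,T]$ and whose initial metrics satisfy \textup{(a)} or \textup{(b)}.
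\end{thm}

\begin{proof}
Rescale so that $T=1$. We show that every subsequence has a further subsequence converging to an $\alpha_0$-flow with an initial $p$-distance isometric to $(X,d)$, with matching base points in case (b). By Theorem \ref{main}, all these limits give the same smooth structure and flow on $X$. The whole sequence then converges.

In case (a), \eqref{separate} shows that a $1$-separated set for $g_i(1)$ is $\frac12c_p$-separated for $d_{p,g_i}$. Since $X$ is compact, such sets have bounded cardinality. So the diameters of $g_i(1)$ are bounded, and a subsequence of the flows converges on a closed manifold $M$. By Lemma \ref{distances}(1), the distances $d_{p,g_i}$ subconverge uniformly to an initial $p$-distance $d'$. It is a metric, so $(M,d')$ is isometric to $(X,d)$.

In case (b), pass to a pointed smooth limit $(M,g(t),x_\infty)$. By Lemma \ref{basic}(3),
$$d_{g_i}\le d_{g_i(t)}+\sqrt t\le t^{-\beta}d_{g_i(1)}+\sqrt t .$$
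So $d_{g_i}$ subconverges locally uniformly to a pseudometric $d'$ on $M$ with $d'\le d_{g(t)}+\sqrt t$. By Corollary \ref{trace}(2), $dV_{g_i}\to dV_{g_0}$ in $L^1_{loc}$.

We check that no part of $X$ is lost at infinity. Suppose that $d_{g_i}(x_i,y)\le L$ and $d_{g_i(1)}(x_i,y)\ge3k$. A minimizing $g_i$-geodesic from $x_i$ to $y$ then contains the centers of $k$ disjoint unit balls of $g_i(1)$. Each of these balls lies in $B_{g_i}(x_i,L+2)$ and has $g_i$-volume at least $c$. The volumes of $B_{g_i}(x_i,L+2)$ are bounded by the measured convergence. Hence $k$ is bounded independently of $i$.

It follows that $(X,d,m,x)$ is the quotient of $(M,d',dV_{g_0},x_\infty)$ by the relation $d'=0$. In particular $d'$ satisfies \eqref{density}, so it is an initial $\infty$-distance. It is therefore a metric, and the quotient map is an isometry.
\end{proof}

\begin{rem}
Apply Theorem \ref{stronger} to the time translates $g(t+s_i)$, with $s_i\to0$, of a single flow. We see that, up to isometry, at most one $\alpha_0$-flow on $(0,T]$ converges as $t\to0$, in the pointed measured Gromov--Hausdorff sense, to a given space satisfying \eqref{density}. This includes noncollapsed $RCD$ spaces and Alexandrov spaces with their Hausdorff measure.
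\end{rem}

For the remaining proofs we use two known facts. First, by the almost Euclidean isoperimetric inequality of Cavalletti and Mondino \cite{CM} and by \cite[Lemma 3.5]{W1}, there are $\epsilon,r>0$ depending only on $n$ and $\delta$ such that $r^{-2}g$ is $\delta$-admissible whenever $g$ satisfies \eqref{ricci}. Second, noncollapsed Gromov--Hausdorff convergence under a Ricci lower bound is measured convergence, with limit measure $\mathcal H^n$ \cite{CC}. The limit satisfies \eqref{density} by Bishop's inequality.

\begin{proof}[\bf Proof of Corollary \ref{limits}]
Take $p=\infty$ and $T'=r^2T$. After rescaling, Theorem \ref{continuity}(b) applies to every sequence satisfying \eqref{ricci} that converges to $X$. This defines the canonical flow. The statement about isometries is Theorem \ref{main}.

Now let $X_k\to X$ in $\mathcal X_\epsilon$. For each $k$ choose a manifold $M_k$ satisfying \eqref{ricci} that is $1/k$-close to $X_k$. We may also require its flow to be $1/k$-close in $C^k$ to that of $X_k$, on the time-$T'$ ball of radius $k$ and for $t\in[T'/k,T']$. Then $M_k\to X$. So the flows of $M_k$, and hence those of $X_k$, converge to the flow of $X$.
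\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{scalar}]
In case (3), volume convergence shows that after a fixed rescaling the $g_i$ satisfy \eqref{ricci} for large $i$. So after a further rescaling, case (3) reduces to case (2).

In cases (1) and (2), let $\bar g(t)$ be the smooth Ricci flow starting from $g$. On a short interval $(0,T_1]$, with $T_1\le T$, it is an $\alpha_0$-flow. Its initial distances include $d_{p,g}$ in case (1) and $d_g$ in case (2). By Theorems \ref{main} and \ref{continuity}, $g_i(t)$ converges smoothly to $\bar g(t)$ for $t\in(0,T_1]$, up to diffeomorphisms. The maximum principle gives $R_{g_i(t)}\ge\kappa$. Hence $R_{\bar g(t)}\ge\kappa$, and letting $t\to0$ gives $R_g\ge\kappa$.

Suppose that $\kappa>0$. For large $i$, the segment from $\bar g(T_1)$ to the pullback of $g_i(T_1)$ consists of metrics of positive scalar curvature. Joining it to the two flows gives the required path.
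\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{expander}]
By the Bishop--Gromov inequality, every rescaling of $h$ satisfies \eqref{ricci}. So $h$ has $\alpha_0$-flows on arbitrarily long time intervals. They agree on their overlaps by Theorem \ref{main}, and define $h(t)$ for all $t\ge0$.

Let $X$ be the given tangent cone at infinity. Apply Theorem \ref{continuity}(b) at every scale. We obtain a flow $g(t)$ on $X$, for $t>0$, that depends only on $X$ and is the smooth limit of $\lambda_i^2h(\lambda_i^{-2}t)$.

By \cite{CC0}, $X$ is a metric cone. Let $D_\lambda$ be its dilation by the factor $\lambda$. The flow $\lambda^2g(\lambda^{-2}t)$ has initial distance $\lambda d$, and $D_\lambda:(X,\lambda d)\to(X,d)$ is an isometry. By Theorem \ref{main}, $D_\lambda$ is a diffeomorphism and
$$D_\lambda^*g(t)=\lambda^2g(\lambda^{-2}t).$$
A continuous one-parameter group of diffeomorphisms is smooth \cite{MZ}. Therefore $g(t)=t\,D_{1/\sqrt t}^*g(1)$ is an expanding Ricci soliton.
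\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S. Angenent and D. Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).

\bibitem{B} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem{BG} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).

\bibitem{CM} F. Cavalletti and A. Mondino, \emph{Almost Euclidean isoperimetric inequalities in spaces satisfying local Ricci curvature lower bounds}, Int. Math. Res. Not. (2020).

\bibitem{CLP} P.-Y. Chan, M.-C. Lee and L. T. Peachey, \emph{Expanding Ricci solitons coming out of weakly PIC1 metric cones}, preprint (2024).

\bibitem{CC0} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

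\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem{Cheng} L. Cheng, \emph{Pseudolocality theorems of Ricci flows on incomplete manifolds}, arXiv:2210.15397.

\bibitem{DSS} A. Deruelle, F. Schulze and M. Simon, \emph{Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds}, arXiv:2203.15313.

\bibitem{F} L. Flower, \emph{On the uniqueness of Ricci flows from certain Alexandrov spaces}, arXiv:2610.03129.

\bibitem{FLS} L. Flower, M.-C. Lee and F. Schulze, \emph{Uniqueness of Ricci flows from singular initial data}, arXiv:2611.06814.

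\bibitem{G} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem{H1} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem{H2} R. S. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995).

\bibitem{HP} S. Huang and Z. Peng, \emph{Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.

\bibitem{Lee} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem{LNN} M.-C. Lee, A. Naber and R. Neumayer, \emph{$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023).

\bibitem{LT} M.-C. Lee and P. M. Topping, \emph{Metric limits of manifolds with positive scalar curvature}, arXiv:2203.01223.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

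\bibitem{N} R. Neumayer, \emph{Epsilon regularity under scalar curvature and entropy lower bounds and volume upper bounds}, preprint (2022).

\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{SSS} O. Schn\"urer, F. Schulze and M. Simon, \emph{Stability of Euclidean space under Ricci flow}, Comm. Anal. Geom. 16 (2008).

\bibitem{SS} F. Schulze and M. Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. 275 (2013).

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem{TY} P. M. Topping and H. Yin, \emph{Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces}, Proc. Lond. Math. Soc. 128 (2024).

\bibitem{W1} B. Wang, \emph{The local entropy along Ricci flow, Part A: the no-local-collapsing theorems}, arXiv:1706.08485.

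\bibitem{W2} B. Wang, \emph{The local entropy along Ricci flow, Part B: the pseudo-locality theorems}, arXiv:2010.09981.

\end{thebibliography}

\end{document}
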